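# Spectrum estimation with limited entanglement is almost as hard as tomography

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that estimating the eigenvalues, or just the von Neumann entropy, of a $d$-dimensional quantum state to small constant error requires $\Omega(d^3/\log^5 d)$ copies under adaptive single-copy measurements. The best previous lower bound was $\Omega(d^2/\log^4 d)$. For spectrum estimation, our bound is within one factor of $\log d$ of the best algorithm at every sufficiently small error. For measurements on $t$ copies at a time, we show that the copy complexity is $\max\{d^3/\sqrt t,\,d^2\}/\varepsilon^2$ up to logarithmic factors, for every $t$.

## 1. Introduction

Let $\rho$ be an unknown state on $\mathbb C^d$. A *$t$-copy protocol* measures successive batches of at most $t$ fresh copies of $\rho$. Batch sizes and measurements may depend on a random seed and on all earlier outcomes. No quantum information is kept between batches.

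Let $n_t(d,\varepsilon)$ be the least number of copies with which such a protocol estimates the sorted spectrum of every $\rho$ to total variation error $\varepsilon$, with probability $2/3$. Put
$$R(d,\varepsilon)=\min\{(\varepsilon\log d)^{-4},\ (\varepsilon\log d)^{-2}\}.$$

### Previous results

- **Unrestricted measurements.** Fanizza, O'Donnell and Wadhwa [FOW] proved a lower bound of $d^{2-o(1)}$ at constant error. Wang [W] proved $\Omega(d^2R(d,\varepsilon))$, and also $\Omega(d^2/\log^4d)$ for entropy estimation at small constant error. Bakshi, Singh and Tan [BST] matched the spectrum bound.
- **Single copies.** Full tomography needs $\Theta(d^3/\varepsilon^2)$ copies [CHLLS]. Pelecanos, Tan, Tang and Wright [PTTW] first showed that the spectrum is cheaper. The best upper bound is $n_1=O(d^3R(d,\varepsilon))$, proved in [BST] and conjectured there to be optimal. The best lower bound was the unrestricted one [BST, Table 1], which leaves a gap of a factor $d$.
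- **Batches of $t$ copies.** Tomography needs $\Theta(\max\{d^3/\sqrt t,d^2\}/\varepsilon^2)$ copies [CLL, PSW, KLMR], so this is an upper bound on $n_t$.

To my knowledge, no lower bound superquadratic in $d$ was known for adaptive spectrum or entropy estimation, for any $t$.

### New results

There are absolute constants $c,C,\varepsilon_0,d_0>0$ such that the following hold for $d\ge d_0$ and $0<\varepsilon\le\varepsilon_0$.

**Theorem 1.** $\displaystyle n_1(d,\varepsilon)\ge c\,\frac{d^3R(d,\varepsilon)}{\log d}.$

**Theorem 2.** Estimating $\mathrm S(\rho)=-\operatorname{tr}\rho\log\rho$ to additive error $\varepsilon$, with probability $2/3$, requires at least $c\,d^3/(\varepsilon\log^5d)$ copies for single-copy protocols.

**Theorem 3.** For every $t\ge1$,
$$n_t(d,\varepsilon)\ge\frac{\max\{d^3/\sqrt t,\ d^2\}}{\varepsilon^2\log^C(d/\varepsilon)}.$$
For $\varepsilon=\varepsilon_0$, the same bound holds for entropy estimation.

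Theorem 1 proves the conjecture of [BST] up to one factor of $\log d$. That last factor remains open. Theorem 3 matches the tomography upper bound up to logarithms.

Theorem 2 shows that single-copy entropy estimation has complexity $\tilde\Theta(d^3/\varepsilon+1/\varepsilon^2)$. The second term is necessary even classically. For the upper bound, $\tilde O(d^3/\varepsilon)$ single-copy measurements give $\hat\rho$ with $D(\rho\|\hat\rho)\le\varepsilon$ [FO]. One then measures $-\log((1-\varepsilon)\hat\rho+\varepsilon I/d)$, whose mean is $\mathrm S(\rho)+O(\varepsilon)$.

### Method

One step of our proof, varying one block of eigenvalues with the rest held fixed, loosely follows an idea of Ye and Barg [YB] from locally private estimation. They cut a high-dimensional prior into one-dimensional slices with well-chosen directions. They then control all slices through an inequality that holds for each output of every admissible mechanism.

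Here a measurement plays the role of the mechanism. We use curves that move a small block of eigenvalues while preserving its first $m-1$ power sums. Along such a curve, the first derivative of an acceptance probability is expressed exactly by an $m$-th matrix derivative. A per-outcome inequality bounds that derivative.

Moment matching is a classical lower-bound tool [WY], used for entangled measurements in [FOW, W]. Liu [L] used moment-preserving curves of Gaussian ensembles, with martingale estimates, for fixed-order moments when $n<d$. Section 6 uses the Young-diagram viewpoint of [CLL] and a quantum form of stochastic localization [E].

**Notation.** Throughout, $d$ is large and $m=\lceil\log d\rceil$. Absolute constants $c,C$ may change from line to line. We write $\|\cdot\|$ for the operator norm and $W_1$ for Wasserstein distance.

## 2. Slicing the prior

Fix a protocol that uses $n$ copies and then accepts or rejects. For $\sigma\succ0$, let $f(\sigma)$ be its acceptance probability on $\sigma/\operatorname{tr}\sigma$. It has the form $\operatorname{tr}(O\sigma^{\otimes n})/(\operatorname{tr}\sigma)^n$, so each of its derivatives is bounded on $\{\sigma\succeq I\}$.

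Let $V\subseteq\mathbb C^d$ have dimension $N$, and let $(F_\alpha)$ be an orthonormal basis of the Hermitian operators on $V$. In matrix units,
$$\sum_\alpha F_\alpha\otimes F_\alpha=\sum_{a,c}e_{ca}\otimes e_{ac},\qquad \sum_\alpha F_\alpha AF_\alpha=(\operatorname{tr}A)I_V. \tag{1}$$
Write $D_\alpha$ for differentiation in direction $F_\alpha$. For an $\operatorname{End}(V)$-valued function $H$, put $\partial H=\sum_\alpha F_\alpha D_\alpha H$. Thus
$$\partial^mf=\sum_{\alpha_1,\dots,\alpha_m}(D_{\alpha_1}\cdots D_{\alpha_m}f)\,F_{\alpha_1}\cdots F_{\alpha_m}.$$
Define
$$K_m(f)=\sup\{\|\partial^mf(\sigma)\|:\ \sigma\succeq I,\ \dim V\ge d/2\}.$$

Call a Lipschitz curve $\theta:[0,1]\to[0,M]^q$ *balanced* if $\sum_j\theta_j^k$ is constant along it for every $1\le k<m$.

**Lemma 4.** Let $\sigma_0\succeq I$ and $N\ge d/2$. Let $g_1,\dots,g_q$ be independent complex Gaussian vectors in $V$ with covariance $I_V/N$, and put
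$$\Phi(\theta)=\mathbb Ef\Big(\sigma_0+\sum_j\theta_jg_jg_j^*\Big).$$
Along a balanced curve of $\ell_1$-length $\ell$, the function $\Phi$ changes by at most $\ell\,(M/N)^{m-1}K_m(f)$.

*Proof.* Evaluate all functions at $\sigma=\sigma_0+\sum_j\theta_jg_jg_j^*$. Gaussian integration by parts states that $\mathbb E[\bar g_{ja}Z]=N^{-1}\mathbb E[\partial Z/\partial g_{ja}]$. Also $\partial\sigma/\partial g_{ja}=\theta_j\sum_c\bar g_{jc}e_{ac}$. Take $Z=(Hg_j)_a$, sum over $a$, and use (1). This gives
$$\mathbb E[g_j^*Hg_j]=\frac1N\mathbb E\operatorname{tr}H+\frac{\theta_j}N\mathbb E[g_j^*(\partial H)g_j].$$
Start from $\partial\Phi/\partial\theta_j=\mathbb E[g_j^*(\partial f)g_j]$ and apply this identity $m-1$ times:
$$\frac{\partial\Phi}{\partial\theta_j}=\sum_{k=1}^{m-1}\frac{\theta_j^{k-1}}{N^k}\,\mathbb E\operatorname{tr}\partial^kf+\Big(\frac{\theta_j}N\Big)^{m-1}\mathbb E[g_j^*(\partial^mf)g_j].$$
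Multiply by $\dot\theta_j$ and sum over $j$. The terms with $k<m$ vanish, since $\sum_j\theta_j^{k-1}\dot\theta_j=0$. The last expectation is at most $K_m(f)$ in modulus, since $\mathbb E\|g_j\|^2=1$. ∎

**Lemma 5.** Let $\mu_0,\mu_1$ be probability measures on $[0,M]$ with equal moments of degree less than $m$. For every integer $r\ge1$ there is a balanced curve in $[0,M]^q$, where $r\le q\le r+3m^5$, of $\ell_1$-length at most $6Mrm^3$. For $i=0,1$, the empirical measure of $\theta(i)$ is within $4Mm^5/r$ of $\mu_i$ in $W_1$.

*Proof.* Rescale $[0,M]$ to $[-1,1]$. Let $G_s$ be the distribution function of $(1-s)\mu_0+s\mu_1$. For $s\in\{0,1/r,\dots,1\}$ and $1\le j\le r$, let $x_j(s)$ be its $(j-\frac12)/r$ quantile. Interpolate linearly in $s$.

At a grid time $s$, the counting function of the $x_j$ is within $1/2$ of $rG_s$. Until the next grid time it lies between its two endpoint values, so it stays within $3/2$ of $rG_s$. Consecutive counting functions differ by at most $2$, so the curve $x$ has $\ell_1$-length at most $4r$.

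Let $T_l$ be the Chebyshev polynomials. For $1\le l<m$ define the errors
$$y_l(s)=r\int T_l\,d\mu_0-\sum_jT_l(x_j(s)).$$
Write $\operatorname{var}$ for the total variation of a function. On $[-1,1]$ we have $\operatorname{var}(T_l)=2l$ and $|T_l'|\le l^2$. Hence $|y_l|\le3m$ and $\operatorname{var}(y_l)\le4rl^2$.

We cancel these errors exactly with extra points. For each $1\le k<m$, add the $k$ roots of $T_k(x)=u_k(s)$, each with multiplicity $12mk^2$. This adds at most $3m^5$ points.

If $u_k=\cos\varphi$, the roots are $\cos((\varphi+2\pi j)/k)$. The sum of $T_l$ over them is $kT_{l/k}(u_k)$ if $k\mid l$, and $0$ otherwise. So the whole curve is balanced if we define, recursively,
$$u_l=\frac{y_l}{12ml^3}-\sum_{j\mid l,\ j\ge2}j^{-3}\,T_j(u_{l/j}).$$
By induction, $|u_l|\le\frac14+\sum_{j\ge2}j^{-3}<\frac12$.

On $[-\frac12,\frac12]$ we have $|T_j'|\le2j/\sqrt3$, and $\frac2{\sqrt3}\sum_{j\ge2}j^{-2}<\frac34$. Therefore
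$$\operatorname{var}(u_l)\le\frac r{3m}+\frac34\max_{k<l}\operatorname{var}(u_k),$$
which gives $\operatorname{var}(u_l)\le4r/(3m)$.

The $k$ roots together travel at most $\frac2{\sqrt3}\operatorname{var}(u_k)\le2r/m$. With multiplicities, the extra points travel at most $8rm^3$. The total length is at most $12rm^3$, or $6Mrm^3$ after scaling back. The endpoint error is at most $M(\frac1{2r}+\frac{3m^5}r)$. ∎

**Proposition 6.** Let $\mu_0,\mu_1$ be as in Lemma 5, and put $\bar\mu_i=\frac12\delta_0+\frac12\mu_i$. There are random $d\times d$ matrices $X_0,X_1\succeq0$, with empirical spectral measures $\hat\mu_0,\hat\mu_1$, such that
$$\mathbb E\,W_1(\hat\mu_i,\bar\mu_i)\le Md^{-1/4} \tag{2}$$
and, for every protocol,
$$|\mathbb Ef(I+X_0)-\mathbb Ef(I+X_1)|\le d^3(2M/d)^mK_m(f). \tag{3}$$

*Proof.* Apply Lemma 5 with $r=\lceil d^{1/3}\rceil$. Put $b=\lfloor d/(2q)\rfloor$ and $N=d-(b-1)q\ge d/2$.

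Let $G$ be an $N\times q$ matrix of independent complex Gaussians of variance $1/N$. With $\Theta=\operatorname{diag}\theta(i)$, let $\mathcal W_i$ be the law of the spectrum of $\Theta^{1/2}G^*G\,\Theta^{1/2}$. Define
$$X_i=U\operatorname{diag}(\xi^1,\dots,\xi^b,0,\dots,0)\,U^*,$$
where $U$ is Haar distributed, each block $\xi^k$ has law $\mathcal W_i$, and all are independent.

We have $\mathbb E\|G^*G-I\|_F^2=q^2/N$. By the Hoffman–Wielandt inequality, the empirical measures of $\xi^k$ and $\theta(i)$ are at expected $W_1$-distance at most $M\sqrt{q/N}$. Also $|bq/d-\frac12|\le q/d$. Together with Lemma 5, the left side of (2) is $O(Mm^5d^{-1/3})$, which proves (2).

For (3), switch the blocks from $\mathcal W_0$ to $\mathcal W_1$ one at a time. Condition on the other $b-1$ blocks and on their columns of $U$. Let $V$ be the orthogonal complement of those columns, so $\dim V=N$.

The remaining block contributes a unitarily invariant matrix on $V$. Its spectrum has the same law as that of $G\Theta G^*$, so the matrix has the law of $\sum_j\theta_j(i)g_jg_j^*$. Lemma 4 therefore applies. The $b$ switches cost at most
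$$b\cdot6Mrm^3(2M/d)^{m-1}K_m(f)\le\tfrac32d^2m^3(2M/d)^mK_m(f).\qquad∎$$

## 3. The derivative bound for single copies

Using the basis $(F_\alpha)$, identify $j$-linear forms on Hermitian operators with tensors in $\operatorname{End}(V)^{\otimes j}$. The *Haagerup norm* $\|\mathsf T\|_{\rm H}$ (see [P]) is the infimum of $\prod_l\|\mathsf A_l\|$ over all representations
$$\mathsf T=\sum_{i_1,\dots,i_{j-1}}\mathsf A_1(i_1)\otimes\mathsf A_2(i_1,i_2)\otimes\cdots\otimes\mathsf A_j(i_{j-1}).$$
Here the $\mathsf A_l$ are block matrices with entries in $\operatorname{End}(V)$, the first a row and the last a column. This is a norm, equal to the operator norm when $j=1$. We use three properties.

- **(H1)** The map $A_1\otimes\cdots\otimes A_j\mapsto A_1\cdots A_j$ is a contraction. To see this, multiply the block matrices.
- **(H2)** Interleaving the factors of $\mathsf T$ and $\mathsf T'$, each in its own order, gives a tensor of norm at most $\|\mathsf T\|_{\rm H}\|\mathsf T'\|_{\rm H}$. To see this, tensor each block matrix with the identity on the other tensor's current index.
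- **(H3)** For Hermitian $A_i$ and $j\ge2$, we have $\|\sum_iA_i^{\otimes j}\|_{\rm H}\le\|\sum_iA_i^2\|\max_i\|A_i\|^{j-2}$. To see this, use a row, diagonal matrices, and a column.

Fix $\sigma\succeq I$ and $V$, and put $s=\operatorname{tr}\sigma\ge d$. For small Hermitian $Y$ on $V$, let $L(Y)$ be the likelihood ratio of the transcript under $\sigma+Y$ against $\sigma$. Then $f(\sigma+Y)=\mathbb E_\sigma[\mathbf 1_{\rm accept}L(Y)]$.

Let $\kappa_j$ be the $j$-th derivative tensor of $\log L$ at $0$. Faà di Bruno's formula, with (H1) and (H2), gives
$$\|\partial^mf(\sigma)\|\le\mathbb E_\sigma\sum_{\pi}\prod_{J\in\pi}\|\kappa_{|J|}\|_{\rm H}, \tag{4}$$
where $\pi$ runs over the set partitions of $\{1,\dots,m\}$.

**Proposition 7.** For a single-copy protocol with $n\ge md$,
$$K_m(f)\le2d\,\big(6\sqrt{mn/d}\big)^m.$$

*Proof.* Let $A_i$ be the POVM element observed in round $i$, or its density if the POVM is continuous. Let $\Pi$ be the projector onto $V$, and put $B_i=\Pi A_i\Pi/\operatorname{tr}(A_i\sigma)$.

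Since $\sigma\succeq I$, every outcome satisfies $0\preceq B_i\preceq I$, and hence $B_i^2\preceq B_i$. Since the POVM sums to the identity, $\mathbb E[B_i\mid\text{past}]=I_V/s$. These two facts play the role of [YB, Lemma 4.2].

The likelihood ratio is $L(Y)=(1+\operatorname{tr}Y/s)^{-n}\prod_i(1+\operatorname{tr}B_iY)$. Hence
$$\kappa_j=(-1)^{j-1}(j-1)!\sum_i\big(B_i^{\otimes j}-(I_V/s)^{\otimes j}\big).$$
Put $\nu=n/d$. Then $\|\sum_iB_i^2\|\le\|\sum_iB_i\|\le\nu+\|\kappa_1\|$. By (H3),
$$\|\kappa_j\|_{\rm H}\le(j-1)!\,(2\nu+\|\kappa_1\|)\qquad(j\ge2).$$
By the exponential formula, for $0<z\le\frac12$ the sum over $\pi$ in (4) is at most
$$m!\,z^{-m}\exp\Big(\sum_{j\ge1}\frac{z^j\|\kappa_j\|_{\rm H}}{j!}\Big)\le m!\,z^{-m}\exp\big(2z\|\kappa_1\|+2\nu z^2\big).$$

The increments $Z_i=B_i-I_V/s$ of $\kappa_1$ are martingale differences. They satisfy $\|Z_i\|\le1$ and $\mathbb E[Z_i^2\mid\text{past}]\preceq I/d$. So $\mathbb E[e^{uZ_i}\mid\text{past}]\preceq e^{u^2/d}I$ for $|u|\le1$.

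Iterating the Golden–Thompson inequality gives $\mathbb E\operatorname{tr}e^{u\kappa_1}\le de^{\nu u^2}$. Thus $\mathbb Ee^{2z\|\kappa_1\|}\le2de^{4\nu z^2}$, and
$$\|\partial^mf(\sigma)\|\le2d\,m!\,z^{-m}e^{6\nu z^2}.$$
Take $z=\sqrt{m/(12\nu)}\le\frac12$, and use $m!\le m^m$ and $12e<36$. ∎

Let $\rho_i=(I+X_i)/\operatorname{tr}(I+X_i)$. By Propositions 6 and 7, a single-copy protocol with $n\ge md$ distinguishes the ensembles $\rho_0$ and $\rho_1$ with advantage at most
$$2d^4\Big(12M\sqrt{mn/d^3}\Big)^m.$$
This is at most $2/d$ when the base is at most $e^{-5}$. A protocol can always be padded with unused copies. Therefore, when $M=O(m^2)$,
$$\text{advantage at least }\tfrac14\ \text{ requires }\ n\ge\frac{c\,d^3}{mM^2}. \tag{5}$$

## 4. Hard spectra

**Lemma 8.** For each integer $1\le a\le m$ there are probability measures $\mu_0,\mu_1$ on $[0,a^2]$ with equal moments of degree less than $m$, mean at most $1$, and
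$$W_1(\mu_0,\mu_1)\ge\frac a{16m}.$$
Moreover, there are absolute constants $u,c>0$ such that, for $a=m$ large,
$$\Big|\int(u+x)\log(u+x)\,d(\mu_0-\mu_1)\Big|\ge c.$$

*Proof.* The Jackson kernel $J(\varphi)=(\sin(a\varphi/2)/\sin(\varphi/2))^4$ is a nonnegative trigonometric polynomial of degree $2a-2$. Its average over the circle is $Z=a(2a^2+1)/3$. For $-4m<j\le4m$ put
$$\varphi_j=\frac{\pi j}{4m},\qquad x_j=a^2\sin^2\frac{\varphi_j}2,\qquad p_j=\frac{J(\varphi_j)}{4mZ},\qquad \mu_i=\sum_{j\equiv i\ (\mathrm{mod}\ 2)}p_j\delta_{x_j}.$$

Each parity class consists of $4m$ equally spaced angles, so it averages trigonometric polynomials of degree less than $4m$ exactly. Hence the $\mu_i$ are probability measures with the required equal moments. The average of $J(\varphi)\sin^2(\varphi/2)$ is $a/2$, so their mean is $a^3/(2Z)\le1$. In the same way, $\sum_{j\text{ odd}}p_j\sin^2(a\varphi_j)=\frac12$.

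For odd $j>0$, the nearest even nodes to $x_j=x_{-j}$ are $x_{j\pm1}$. By concavity of the sine on $[0,\pi]$, and since $|\sin a\varphi|\le a|\sin\varphi|$,
$$|x_{j\pm1}-x_j|=a^2\sin\Big(\varphi_j\pm\frac\pi{8m}\Big)\sin\frac\pi{8m}\ge\frac{a^2}{8m}\sin\varphi_j\ge\frac a{8m}\sin^2(a\varphi_j).$$
Averaging under $\mu_1$ gives the bound on $W_1$.

Now let $a=m\to\infty$. We have $x_j\le j^2$, and $p_j\le96/j^4$ for $j\ne0$. For fixed $j$,
$$x_j\to x_j^\infty=(\pi j/8)^2,\qquad p_j\to p_j^\infty=\frac38\Big(\frac{\sin(\pi j/8)}{\pi j/8}\Big)^4,$$
with $p_0^\infty=\frac38$. By dominated convergence, the integral in the statement tends to
$$\Psi(u)=\sum_{j\in\mathbb Z}(-1)^jp_j^\infty(u+x_j^\infty)\log(u+x_j^\infty).$$
As $u\downarrow0$ we have $\Psi''(u)=\frac3{8u}+O(1)$, so $\Psi$ is not identically zero. Fix $u>0$ with $\Psi(u)\ne0$. ∎

## 5. Proofs of Theorems 1 and 2

In both proofs we apply Proposition 6 and write
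$$w=W_1(\hat\mu_i,\bar\mu_i),\qquad \hat s=1+\int x\,d\hat\mu_i,\qquad \bar s=1+\int x\,d\bar\mu_i.$$
The number $\bar s$ does not depend on $i$, and $|\hat s-\bar s|\le w$.

**Proof of Theorem 1.** Let $\varepsilon\le1/240$ and $\beta=240\varepsilon m$. Take the measures of Lemma 8 with $a=\lceil\beta\rceil$ and dilate them by $\beta/a$. Then
$$M\le\beta(1+\beta),\qquad \bar s\le\tfrac32,\qquad W_1(\bar\mu_0,\bar\mu_1)\ge\frac\beta{32m}.$$

Let $\zeta_i$ be the image of $\bar\mu_i$ under $x\mapsto(1+x)/\bar s$. Then $W_1(\zeta_0,\zeta_1)\ge5\varepsilon$. The spectral measure of $d\cdot\rho_i$ is the image of $\hat\mu_i$ under $x\mapsto(1+x)/\hat s$, so it is within $2w$ of $\zeta_i$. By (2), $\mathbb Ew/\varepsilon\to0$ as $d\to\infty$, uniformly in $\varepsilon$.

A spectrum estimate with total variation error $\varepsilon$ locates this spectral measure to within $2\varepsilon$ in $W_1$. Choosing the nearer of $\zeta_0,\zeta_1$ therefore distinguishes the ensembles with advantage $\frac13-o(1)$. By (5),
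$$n\ge \frac{c\,d^3}{m\beta^2(1+\beta)^2},$$
which is the claimed bound. ∎

**Proof of Theorem 2.** Take $a=m$ in Lemma 8 and dilate by $1/u$. Then $M=O(m^2)$ and $\bar s=O(1)$. We have
$$\mathrm S(\rho_i)=\log d+\log\hat s-\frac1{\hat s}\int(1+x)\log(1+x)\,d\hat\mu_i.$$
Let $\mathrm S_i$ be the same expression with $\bar s$ and $\bar\mu_i$. Lemma 8 gives $|\mathrm S_0-\mathrm S_1|\ge c_1$ for an absolute constant $c_1>0$.

With probability $1-o(1)$ we have $w\le d^{-1/5}$. In that case $\|X_i\|\le\operatorname{tr}X_i=O(d)$, and the integrand is $O(\log d)$-Lipschitz on the relevant range. Hence $\mathrm S(\rho_i)=\mathrm S_i+o(1)$.

Take $\varepsilon_0\le c_1/4$ and put $\eta=4\varepsilon/c_1$. The $(d+1)$-dimensional state $\eta\rho_i\oplus(1-\eta)$ has entropy $\eta\,\mathrm S(\rho_i)$ plus a known constant. So an $\varepsilon$-accurate estimate of its entropy identifies $i$ with probability $1-o(1)$.

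Preparing one copy of this state consumes a copy of $\rho_i$ with probability $\eta$. By Markov's inequality, an $n$-copy protocol can be simulated from $100\eta n$ copies of $\rho_i$, except with probability $1/100$. Now (5) gives $100\eta n\ge cd^3/m^5$. ∎

## 6. Batches of $t$ copies

**Proposition 9.** Let $t\le d^2\le n$, and put
$$\nu=n\sqrt t/d,\qquad\Delta=\sqrt\nu+(d^2\nu)^{1/4},\qquad\Lambda=\log(nd).$$
Every $t$-copy protocol with $n$ copies satisfies $K_m(f)\le(\Lambda^C\Delta)^m$.

**Proof of Theorem 3.** Put $\ell=\log(d/\varepsilon)$ and $n=\lfloor d^3/(\sqrt t\,\varepsilon^2\ell^A)\rfloor$, where $A$ is a large constant.

If $n<d^2/\varepsilon^2$, then $d^3/\sqrt t\le2d^2\ell^A$. The theorem then follows from Wang's bounds quoted in Section 1.

Otherwise $t\le d^2\le n$, and Proposition 9 applies. The ensembles in the proof of Theorem 1 have $M\le C\varepsilon m^2$. Also $\varepsilon\Delta/d\le2\ell^{-A/4}$ and $\Lambda\le4\ell$. By (3), the advantage is at most $d^3(\ell^{C-A/4})^m$, which is $o(1)$ for large $A$. So $n$ copies do not suffice. For entropy at error $\varepsilon_0$, apply the same calculation to the ensembles $\rho_0,\rho_1$ in the proof of Theorem 2. ∎

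The rest of this section proves Proposition 9. Merge consecutive batches and pad with unused copies. This changes $n$ and $t$ by constant factors, and lets us assume there are $n/t$ rounds of exactly $t$ copies, with
$$t\le2d^2,\qquad t\le\nu.$$

Write $x\lesssim y$ for $x\le\Lambda^Cy$, and likewise in the semidefinite order. We will show that, with probability at least $1-e^{-\Lambda^3}$,
$$\|\kappa_j\|_{\rm H}^{1/j}\lesssim\Delta\qquad\text{for all }j\le m. \tag{6}$$
We will also show that $\|\kappa_j\|_{\rm H}\le(nd)^{Cj}$ always. Since $m\le\Lambda$ and there are at most $m^m$ partitions, (4) then gives the proposition.

### 6.1 One round

The state proportional to $\sigma+Y=(I_V+Y)+(\sigma-I_V)$ is a mixture of two components, and the second does not depend on $Y$. We add two pieces of information to each round of the transcript:

- which copies came from the first component, say $k$ of them;
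- the Young diagram $\lambda\vdash k$ found by projecting those copies onto the Schur–Weyl isotypic subspaces $\mathcal H_\lambda\subseteq V^{\otimes k}$.

The projectors commute with $(I+Y)^{\otimes k}$. So $f$ is unchanged, and (4) holds for the enlarged transcript. The likelihood ratio of a round is
$$\frac{\operatorname{tr}[\omega(I+Y)^{\otimes k}]}{(1+\operatorname{tr}Y/s)^t}. \tag{7}$$
Here $\omega$ is the effective POVM element on $\mathcal H_\lambda$, normalized to be a density matrix.

From now on $\mathbb E$ is expectation over one round given the past, at $Y=0$. A sum without an index runs over rounds. We have $k\sim\operatorname{Bin}(t,N/s)$, and completeness of the POVM gives $\mathbb E[\omega\mid k]=I/N^k$.

Put $h=\lceil\Lambda^4\sqrt t\rceil$. Then
$$h\lesssim d,\qquad h^2\lesssim\nu,\qquad nh\lesssim d\nu.$$
Call a round *good* if $\lambda$ has at most $h$ rows and at most $h$ columns.

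Given $k$, the diagram $\lambda$ is distributed as the RSK shape of a uniform word in $[N]^k$ (see [OW]). Its first row and column are the lengths of the longest weakly increasing and strictly decreasing subsequences. A union bound gives
$$\Pr(\text{bad})\le2\binom th\binom{N+h-1}hN^{-h}\le2\Big(\frac{e^2t(1+h/N)}{h^2}\Big)^h\le e^{-\Lambda^4}.$$

Write $\hat A=\sum_{i\le k}A^{(i)}$, where $A^{(i)}$ acts on copy $i$, and write $\langle O\rangle=\operatorname{tr}\omega O$. The numerator of (7) has derivative tensors
$$\Gamma_j(Y_1,\dots,Y_j)=\sum_{i_1,\dots,i_j\text{ distinct}}\langle Y_1^{(i_1)}\cdots Y_j^{(i_j)}\rangle.$$
The matrix $\Gamma=\Gamma_1\succeq0$ is the sum of the one-copy marginals of $\omega$. The first two means are
$$\mathbb E\Gamma=(t/s)I,\qquad \mathbb E\Gamma_2=t(t-1)s^{-2}I\otimes I.$$

The operator $\mathsf J=\sum_\alpha F_\alpha\otimes\hat F_\alpha=\sum_i\mathrm{Swap}_{0i}$ is a Jucys–Murphy element. Its eigenvalues on $V\otimes\mathcal H_\lambda$ are contents of boxes that can be added to $\lambda$ [OV]. In a good round, therefore, $\|\mathsf J\|\le h$ and $\Gamma=\langle\mathsf J\rangle\preceq hI$.

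We use the matrix Freedman inequality [T] in the following form. Let $Z$ be an adapted rectangular matrix of size $\operatorname{poly}(d)$, one for each round. Suppose $\|Z\|\le b$ and $\|\mathbb EZZ^*\|,\|\mathbb EZ^*Z\|\le v$. Then, except with probability $e^{-\Lambda^4}$,
$$\Big\|\sum(Z-\mathbb EZ)\Big\|\lesssim b+\sqrt{vn/t}. \tag{8}$$
We apply (8) a bounded number of times. We work on the event that all these applications succeed and all rounds are good, which has probability at least $1-e^{-\Lambda^3}$.

### 6.2 Orders $j\ge3$

We claim that $\|\Gamma_j\|_{\rm H}\le j!\,(2h)^j$ in a good round, for all $j\le m$.

The indicator that $i_1,\dots,i_j$ are distinct equals $\det[\delta_{i_ai_b}]$. So $\Gamma_j$ is a signed sum over $j!$ permutations, with the indices constant on each cycle.

Fix a permutation with $p$ fixed points, and fix the indices of its other cycles. There are at most $t^{(j-p)/2}\le h^{j-p}$ choices, and they occupy a set $\mathcal Q$ of at most $j$ copies. What remains is a form $\langle O_1(Y_1)\cdots O_j(Y_j)\rangle$. In $p$ positions $O_l(Y)=\hat Y$, and in the others $O_l(Y)=Y^{(i)}$ for some $i\in\mathcal Q$.

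All these operators preserve the subspace on which the copies outside $\mathcal Q$ have a diagram contained in $\lambda$. By the branching rule, this subspace contains $\mathcal H_\lambda$. On it, $\|\mathsf J\|\le h+j\le2h$.

For pure $\omega$, represent the form by the block matrices $\sum_\alpha F_\alpha\otimes O_l(F_\alpha)$ on this subspace, with the unit vector of $\omega$ at both ends. Each block matrix is $\mathsf J$ or a swap, so the form has norm at most $(2h)^p$. Convexity extends this to mixed $\omega$, and the claim follows.

By the moment–cumulant formula and (H2), the $j$-th derivative of the logarithm of (7) has norm at most $(2j^3h)^j+j!\,t/d^j$. Hence
$$\|\kappa_j\|_{\rm H}\le(n/t)\,(\Lambda^C\sqrt t)^j.$$
Since $d\nu\le\Delta^3$ and $t\le\Delta^2$, for $j\ge3$ we have
$$(n/t)\,t^{j/2}=d\nu\,t^{(j-3)/2}\le\Delta^j.$$
This proves (6) for $j\ge3$. The same argument with $h+t$ in place of $h$ applies to all rounds, and gives $\|\kappa_j\|_{\rm H}\le(nd)^{Cj}$ for every $j\le m$.

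### 6.3 Order one

From now on, set $\Gamma$, $\Gamma_2$ and all forms built from $\omega$ to zero in bad rounds. This changes $\sum\mathbb E\Gamma$ and $\sum\mathbb E\Gamma_2$ by at most $1$ in norm.

On our event, $\kappa_1=\sum(\Gamma-(t/s)I)$. Since $\mathbb E\Gamma^2\preceq(ht/d)I$, inequality (8) gives
$$\|\kappa_1\|\lesssim\sqrt\nu\le\Delta.$$
Because $\sqrt\nu\le n/d$, we also get $\|\sum\Gamma\|\lesssim n/d$.

### 6.4 Order two

Here
$$\kappa_2=\sum\big(\Gamma_2-\Gamma\otimes\Gamma+ts^{-2}I\otimes I\big).$$
By (H3), $\|\sum\Gamma\otimes\Gamma\|_{\rm H}\le h\|\sum\Gamma\|\lesssim\nu$. The terms $\mathbb E\Gamma_2+ts^{-2}I\otimes I$ sum to norm at most $nt/d^2+1\lesssim\nu$. It therefore suffices to prove
$$\Big\|\sum(D-\mathbb ED)\Big\|_{\rm H}\lesssim\nu+d\sqrt\nu \tag{9}$$
for $D=\Gamma_2$. We describe two kinds of forms that satisfy (9), and then decompose $\Gamma_2$ into such forms.

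Regard a real symmetric 2-tensor $D$ as a quadratic form, or as an operator on the Hermitian matrices. Write $\mathrm{Id}$ for the identity operator on that space. Define
$$\tau(D)=\sum_{\alpha,\beta}D_{\alpha\beta}F_\alpha F_\beta,\qquad\mathsf r(D)=(DF_1,\dots,DF_{N^2}).$$
The map $\tau$ is positive, $\tau(\mathrm{Id})=NI$, and $\mathsf r(D)\mathsf r(D)^*=\tau(D^2)$. Since $D=\sum_\alpha DF_\alpha\otimes F_\alpha$,
$$\|D\|_{\rm H}\le\sqrt N\,\|\mathsf r(D)\|. \tag{10}$$
If $D\succeq0$, then (H3) and the identity $\mathsf r(D)=\mathsf r(D^{1/2})(D^{1/2}\otimes I)$ give
$$\|D\|_{\rm H}\le\|\tau(D)\|,\qquad\mathsf r(D)^*\mathsf r(D)\preceq\|\tau(D)\|\,D\otimes I. \tag{11}$$

**Small forms.** Call $D\succeq0$ *small* if
$$\tau(D)\lesssim h^2I,\qquad\mathbb E\tau(D)\lesssim(ht/d)I.$$
By (8), both $\sum\tau(D)$ and $\sum\mathbb E\tau(D)$ have norm $\lesssim\nu$. So (11) gives (9).

**Tame forms.** Call $D\succeq0$ *tame* if
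$$\tau(D)\lesssim dh\,I,\quad\tau(D^2)\lesssim dh^2I,\quad\mathbb ED\lesssim(t/d)\,\mathrm{Id},\quad\mathbb E\tau(D^2)\lesssim ht\,I.$$
By (11), we may apply (8) to $\mathsf r(D)$ with $b\lesssim h\sqrt d$ and $v\lesssim ht$. The resulting bound is $\lesssim\sqrt{d\nu}$, so (10) gives (9). In particular, $D$ is tame whenever
$$0\preceq D\lesssim h\,\mathrm{Id},\qquad\mathbb ED\lesssim(t/d)\,\mathrm{Id}. \tag{12}$$

**First decomposition.** Let $A^\circ$ denote the traceless part of $A$. Define the quadratic forms $P(A)=\langle(\widehat{A^\circ})^2\rangle$ and $Q(A)=\operatorname{tr}\Gamma A^2$. Expanding $\langle\hat A^2\rangle$ gives
$$\Gamma_2=P-Q+\Gamma\otimes\Gamma-\Gamma^\circ\otimes\Gamma^\circ.$$
The form $Q$ satisfies (12). The last two forms are small, because $\Gamma^2\preceq h\Gamma$ and
$$(\Gamma^\circ)^2\preceq h\big(\Gamma+N^{-1}(\operatorname{tr}\Gamma)I\big). \tag{13}$$

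**Decomposition of $P$.** Starting from $\omega_0=\omega$, run the continuous-measurement equation
$$d\omega_x=\mathcal L\omega_x\,dx+\sum_\alpha\big(\hat F_\alpha\omega_x+\omega_x\hat F_\alpha-2\langle\hat F_\alpha\rangle_x\,\omega_x\big)\,dW_\alpha,\qquad\mathcal L=-\tfrac12\sum_\alpha[\hat F_\alpha,[\hat F_\alpha,\cdot\,]].$$
The $W_\alpha$ are independent Brownian motions, used only in the analysis. The equation has a solution in the density matrices on $\mathcal H_\lambda$ [BG].

Let $\mathbf E$ average over the Brownian motions. Let $G_x$ and $P_x$ be the analogues of $\Gamma$ and $P$ for $\omega_x$. Then $0\preceq G_x\preceq hI$, so (13) holds for $G_x$. Since $\mathbf E\omega_x=e^{x\mathcal L}\omega$ and $\mathcal LI=0$, the overall average of $\omega_x$ given $k$ is still $I/N^k$. Hence
$$\mathbb E\mathbf EG_x\preceq(t/d)I,\qquad\mathbb E\mathbf EP_x\preceq(t/d)\,\mathrm{Id}. \tag{14}$$

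Write $P_x=G_x^\circ\otimes G_x^\circ+\Xi_x$, where $\Xi_x(A)\ge0$ is the variance of $\hat A$ in $\omega_x$. From $[\hat A,\hat B]=\widehat{[A,B]}$ and (1),
$$\tau(\Xi_x)=\langle\mathsf J^2\rangle_x+\tfrac12(NG_x-kI)-G_x^2.$$
Consequently
$$\tau(\Xi_x)\preceq\tau(P_x)\lesssim dh\,I. \tag{15}$$

For traceless $A$, the same identities give
$$\mathcal L\hat A=-N\hat A,\qquad\mathcal L(\hat A^2)=-2N\hat A^2+\sum_\alpha\big(\widehat{i[F_\alpha,A]}\big)^2.$$
Thus $\frac d{dx}(e^{2Nx}\mathbf EP_x)=e^{2Nx}\mathbf E\Upsilon_x$, where $\Upsilon_x(A)=\sum_\alpha P_x(i[F_\alpha,A])$. Integrate from $0$ to $x$, and then average over $x\in[0,1/N]$. This gives $P=D_1+D_2-D_3$ with the positive semidefinite forms
$$D_1=N\int_0^{1/N}e^{2Nx}\,\mathbf E[G_x^\circ\otimes G_x^\circ]\,dx,\qquad D_2=N\int_0^{1/N}e^{2Nx}\,\mathbf E\Xi_x\,dx,$$
$$D_3=\int_0^{1/N}(1-Nx)\,e^{2Nx}\,\mathbf E\Upsilon_x\,dx.$$

*The form $D_1$ is small,* by (13) and (14).

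*The form $D_3$ is tame.* Write $P_x=\sum_lH_l\otimes H_l$ with $H_l$ Hermitian. Then
$$\Upsilon_x(A)=\sum_l\|[A,H_l]\|_F^2\le4\operatorname{tr}\big(A^2\tau(P_x)\big).$$
So (14) and (15) give (12).

*The form $D_2$ is tame.* The conditions on $\tau(D_2)$ and $\mathbb ED_2$ follow from (15) and (14). For the other two, the stochastic equation gives
$$d(e^{Nx}G_x^\circ)=2e^{Nx}\sum_\alpha(\Xi_xF_\alpha)\,dW_\alpha.$$
By the Itô isometry,
$$4\int_0^{1/N}e^{2Nx}\,\mathbf E\tau(\Xi_x^2)\,dx\preceq e^2\,\mathbf E(G_{1/N}^\circ)^2.$$
Operator convexity of the square now gives $\tau(D_2^2)\preceq CN\,\mathbf E(G_{1/N}^\circ)^2$. By (13) and (14), this has norm $\lesssim dh^2$ and mean $\lesssim ht\,I$, as required.

So $\Gamma_2$ is a signed sum of six small or tame forms. This proves (9), hence (6) for $j=2$, and completes the proof of Proposition 9. ∎
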